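\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CMon}{\mathbf{CMon}}
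\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Ample groupoids, spectra, and simple groups]
{Ample groupoids, connective spectra, and finitely presented simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that every connective spectrum is the $K$-theory of an ample
groupoid, and hence of an assembler.  For a finite simply connected
spectrum $X$, the groupoid can be chosen so that its topological full group
$G$ is simple and of type $F_\infty$, with $BG^+\simeq\Omega^\infty X$.  The
finiteness of $G$ comes from a general criterion involving colimits and
tensor products of permutative categories.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

In \cite{Th}, Thomason proved that every connective spectrum is the
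$K$-theory of a permutative category.  The permutative categories that come
from cutting and pasting are of a very special kind, since any two
decompositions of an object have a common refinement.  Their $K$-theory was
introduced by Zakharevich \cite{Za} in the language of assemblers, and by Li
\cite{Li} in that of ample groupoids.  Thomason's construction does not
produce common refinements, so it leaves open which spectra occur in these
theories.  Our first theorem says that all connective spectra do.

\begin{theorem}\label{all}
Every connective spectrum $X$ is equivalent to the $K$-theory of an
effective ample groupoid $\cG$, and to the $K$-theory of an assembler.  If
the homotopy groups of $X$ are countable, then $\cG$ can also be taken
second countable, minimal and purely infinite, with a Cantor set as its unit
space.
\end{theorem}

Much of the interest of the question lies in group theory.  Topological full
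groups of ample groupoids, such as Thompson's group $V$, are a main source
of finitely presented infinite simple groups.  Szymik and Wahl \cite{SW}
identified the homology of the Higman--Thompson groups with that of the
infinite loop spaces of Moore spectra, and Li \cite{Li} extended this to
full groups of minimal groupoids with comparison.  Now every finite
connected complex has the homology of a finitely presented group
\cite{KT,BDH}, but the groups in that theorem are built by amalgamation, and
they say nothing about the homology that a finitely presented \emph{simple}
group can have.  Our main result realizes the infinite loop space of every
finite simply connected spectrum.  Recall that $G$ has \emph{type
$F_\infty$} if $BG$ has a CW model with finite skeleta; such a group is
finitely presented.

\begin{theorem}\label{simple}
Let $X$ be a finite spectrum with $\pi_iX=0$ for $i\le0$.  Then the groupoid
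of Theorem \ref{all} can be chosen so that its topological full group $G$
has type $F_\infty$ and admits an acyclic map $BG\to\Omega^\infty X$.  If
also $\pi_1X=0$, then $G$ is simple and $BG^+\simeq\Omega^\infty X$.
\end{theorem}

There are only countably many finitely presented groups, so ``finite''
cannot be weakened to ``having finite skeleta.''  The weaker hypothesis does
suffice in any finite range of degrees.

\begin{corollary}\label{homology}
Each of the following is satisfied by some infinite simple group $G$ of type
$F_\infty$.
\begin{enumerate}
\item There is an $n$-connected map $BG^+\to Y$, for any given $n$ and any
given simply connected infinite loop space $Y$ with finitely generated
homotopy groups.
\item $H_i(G;\Z)$ vanishes for $0<i<k$ and is $A_i$ for $k\le i<2k$, for any
given $k\ge2$ and finitely generated abelian groups $A_i$.
\item $H^*(G;\Q)$ is any given free graded commutative algebra on finitely
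many generators of degrees at least $2$.
\end{enumerate}
\end{corollary}

Our use of colimits and tensor products is in the spirit of Elmendorf and
Mandell \cite{EM}.  They placed
permutative categories inside a cocomplete, closed symmetric monoidal
category to which $K$-theory extends multiplicatively, and then worked with
tensor products of powers of one small object.  Their larger category
consists of multicategories.  We need homotopy colimits, so we use its
homotopy invariant counterpart, the $E_\infty$-monoids of \cite{GGN}.  A
general colimit destroys common refinements, but tensor products and two
special kinds of colimit do not.  With these we build a single groupoid
$\cT$ that serves as a cone on a point, and its tensor powers let us attach
arbitrary cells.

The larger category also accounts for the finiteness in Theorem
\ref{simple}.  Write $M(\cG)$ for the $E_\infty$-monoid of $\cG$.  Almost
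compactness (Definition \ref{ac}) is a finiteness condition on monoids that
finite colimits and tensor products preserve for formal reasons, and our
last main result converts it into a statement about groups.

\begin{theorem}\label{finite}
Let $\cG$ be a minimal purely infinite ample groupoid with compact unit
space and $\pi_0K(\cG)=0$.  If $M(\cG)$ is almost compact, then the
topological full group of $\cG$ has type $F_\infty$.
\end{theorem}

Thomason's theorem was reproved by Mandell \cite{Man}, and it has versions
for multicategories \cite{FK}, Waldhausen categories \cite{CC} and stable
$\infty$-categories \cite{RSW}.  None of these supplies common refinements.
The work closest to Theorem \ref{simple} computes the homology of particular
families of full groups \cite{SW,Li,KLMMS,MiSt,PW}, coming for instance from
shifts of finite type, their products, and self-similar groups.  We know of
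no earlier result in which an arbitrary finite spectrum is prescribed.
Earlier criteria for type $F_\infty$, such as \cite{Br2,Mat,Thu}, require a
specific combinatorial structure.  Theorem \ref{finite} instead deduces the
general case from Brown's theorem that $V$ has type $F_\infty$; it is
similar in spirit to Farley's theorem on diagram groups of finite semigroups
\cite{Fa}.  Our two colimits are modelled on Toeplitz extensions and on
Pimsner's algebras \cite{Pi}, and Lemma \ref{P} borrows the idea of
enlarging a cyclic group of germs from Belk, Hyde and Matucci \cite{BHM}.
The groupoids we construct have non-Hausdorff arrow spaces, as allowed in
\cite{Li}, and we do not claim that this can be avoided.

Section \ref{figures} defines $M(\cG)$ and shows that it takes products to
tensor products.  Section \ref{colimits} constructs the two colimits.
Section \ref{groups} treats full groups and proves Theorem \ref{finite}.  We
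build $\cT$ in Section \ref{cone}, and Section \ref{realization} uses it to
prove the remaining statements.

\section{The Monoid of Figures}\label{figures}

We first describe the category in which our constructions take place.  Let
$\CMon$ be the $\infty$-category of $E_\infty$-monoids in spaces, which we
simply call \emph{monoids}.  Its finite coproducts are products, its
filtered colimits and geometric realizations are computed on underlying
spaces, and the pushout of $M\leftarrow I\to N$ is the bar construction
$|M\times I^\bullet\times N|$.  By \cite[Theorem 5.1]{GGN} it has a closed
symmetric monoidal structure for which the free functor $\Fr$ from spaces
and the group completion functor $K$ to spectra are symmetric monoidal.
Both functors preserve colimits, and $K\Fr(Z)=\Sigma^\infty_+Z$.  We write
$\one=\Fr(*)$ for the unit and $\Sph$ for the sphere spectrum.

The $1$-truncated monoids are the symmetric monoidal groupoids, and the maps
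between them are the strong symmetric monoidal functors.  For these we use
the group completion theorem in the following form.

\begin{theorem}[\cite{MS,RW}]\label{gc}
Let $M$ be a symmetric monoidal groupoid with objects $w_1,w_2,\dots$ such
that, for each $k$, every object is a summand of $w_k+\dots+w_l$ for some
$l$.  Then the natural map
\[
B\bigl(\colim_l\Aut(w_1+\dots+w_l)\bigr)\to\Omega^\infty_0K(M)
\]
is acyclic.
\end{theorem}

An \emph{ample groupoid} is an \'etale topological groupoid $\cG$ whose unit
space $\cG^0$ is Hausdorff and has a basis of compact open sets.  Each arrow
determines a germ of a homeomorphism of $\cG^0$.  We call an arrow
\emph{idle} if this germ is an identity although the arrow is not, and $\cG$
is \emph{effective} if it has no idle arrows.

\begin{definition}
A \emph{figure} of $\cG$ is a compact Hausdorff space with a local
homeomorphism to $\cG^0$; it is thus a finite disjoint union of compact open
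subsets of $\cG^0$.  A \emph{congruence} $a\to b$ is a homeomorphism $h$
together with a continuous choice, for $\xi\in a$, of an arrow from the
image of $\xi$ to the image of $h\xi$.  An \emph{embedding} is a congruence
onto a clopen subset, and a figure is \emph{full} if every figure embeds in
a multiple of it.  Figures and congruences form a symmetric monoidal
groupoid $M(\cG)$ under disjoint union, and we put $K(\cG)=K(M(\cG))$.
\end{definition}

Up to equivalence, $M(\cG)$ is the permutative category of \cite{Li}.  When
$\cG^0$ is compact, $\Aut(\cG^0)$ is the \emph{topological full group}.  A
congruence is determined near $\xi$ by the point $h\xi$ and the arrow chosen
at $\xi$, which make up its \emph{germ}.

An \'etale homomorphism of groupoids induces a map of monoids.  This is an
equivalence if the homomorphism is fully faithful and its image meets every
orbit, so we may replace groupoids by Morita equivalent ones.  The functor
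$M$ takes disjoint unions to coproducts, and directed unions of open
subgroupoids to colimits.  A group $\Lambda$, viewed as a groupoid with one
unit, has $M(\Lambda)=\Fr(B\Lambda)$.  The definition of $M$ also makes
sense for the possibly non-Hausdorff spaces $\cG^{(p)}$ of $p$ composable
arrows, viewed as groupoids with only identities.

Given a locally constant homomorphism $c$ from $\cG$ to a group $\Lambda$,
let $\cG^c$ be the skew product.  It has unit space $\cG^0\times\Lambda$ and
an arrow $(\xi,\lambda)\to(\xi',c(\gamma)\lambda)$ for each
$\gamma\colon\xi\to\xi'$, and $\Lambda$ acts on it by right translation.

\begin{lemma}\label{descent}
There are natural equivalences of monoids
\[
|M(\cG^{(\bullet)})|\simeq M(\cG)\qquad\text{and}\qquad
\colim_{B\Lambda}M(\cG^c)\simeq M(\cG).
\]
\end{lemma}

\begin{proof}
The maps $M(\cG^0)\to M(\cG)$ and $M(\cG^c)\to M(\cG)$ are surjective on
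components, so $M(\cG)$ is the realization of the \v Cech nerve of either.
A $p$-simplex of the first nerve is a chain of $p$ congruences, which
amounts to a figure of $\cG^{(p)}$.  A $p$-simplex of the second amounts to
a figure of $\cG^c$ with a locally constant function to $\Lambda^p$.  The
second nerve is therefore the bar construction
$p\mapsto\coprod_{\Lambda^p}M(\cG^c)$ for the action of $\Lambda$.
\end{proof}

The cartesian product of figures is a bilinear pairing, as in \cite{EM}.  It
gives a map $M(\cG)\to\Hom(M(\cH),M(\cG\times\cH))$, and it turns out to be
universal.

\begin{proposition}\label{kunneth}
The map $M(\cG)\otimes M(\cH)\to M(\cG\times\cH)$ is an equivalence.  In
particular, $K(\cG\times\cH)\simeq K(\cG)\wedge K(\cH)$.
\end{proposition}

\begin{proof}
Lemma \ref{descent} reduces us to the case of two spaces.  Cover each by
compact open Hausdorff subsets and apply the lemma to the \v Cech groupoids
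of the covers; this reduces us to Hausdorff spaces.  Passing to directed
unions, we may assume that they are compact.  If $Y=\lim Y_i$ with the $Y_i$
finite, then $M(Y)$ is the groupoid of finite covering spaces of $Y$, which
is the filtered colimit of the $M(Y_i)$ under pullback.  The pairing
commutes with pullback, and for finite sets it is the equivalence
$\Fr(Y)\otimes\Fr(Y')\simeq\Fr(Y\times Y')$.
\end{proof}

We end the section with the finiteness condition of Theorem \ref{finite}.

\begin{definition}\label{ac}
A monoid $M$ is \emph{almost compact} if, for every $n$, the functor
$\Map(M,-)$ preserves filtered colimits of $n$-truncated monoids.  An ample
groupoid $\cG$ is \emph{finitary} if $M(\cG)$ is almost compact.
\end{definition}

\begin{lemma}\label{closure}
The almost compact monoids include $\one$, and are closed under finite
colimits, tensor products, and colimits indexed by spaces with finite
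skeleta.  A finitary groupoid has a full figure.
\end{lemma}

\begin{proof}
The functor $\Map(\one,-)$ is the underlying space.  Filtered colimits
commute with finite limits, and a limit of $n$-truncated spaces indexed by a
CW complex can be computed on its $(n+2)$-skeleton.  If $N$ is almost
compact, then $\Hom(N,-)$ preserves $n$-truncated monoids and their filtered
colimits, which handles tensor products.  Finally, the case $n=0$ shows that
$\pi_0M(\cG)$ is finitely generated when $\cG$ is finitary, and the sum of
the generators is full.
\end{proof}

\section{Gluing and Substitution}\label{colimits}

This section exhibits two kinds of colimit in $\CMon$ that are again monoids
of figures.  For the first, fix an open invariant subset $O\subset\cG^0$
with complement $Y$.  We write $\cG|O$ and $\cG|Y$ for the restrictions, and
$a_O$ and $a_Y$ for the corresponding parts of a figure $a$.

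\begin{construction}\label{glue}
Let $\cH$ be an ample groupoid and $\Phi\colon M(\cG|O)\to M(\cH)$ any map of
monoids.  For a figure $a$ of $\cG$, an inclusion $i\subset i'$ of compact
open subsets of $a_O$ gives an embedding $\Phi(i)\to\Phi(i')$.  Let
$\Phi(a_O)$ be the union of the $\Phi(i)$.  By Stone duality there is a
continuous map $\Phi(a_O)\to a_O$ under which $i$ has preimage $\Phi(i)$.
Put
\[
\Phi(a)=\Phi(a_O)\sqcup a_Y,
\]
with the topology generated by the open subsets of $\Phi(a_O)$ and the
preimages of open subsets of $a$.  This space is compact, Hausdorff and
totally disconnected.  A congruence $g\colon a\to b$ induces a homeomorphism
$\Phi(g)$ covering it, which is a congruence of $\cH$ on each $\Phi(i)$.

The \emph{glued groupoid} $\cG\cup_\Phi\cH$ has unit space
$\cH^0\sqcup\coprod_U\Phi(U)$, where $U$ runs through a cover of $\cG^0$ by
compact open sets.  Arrows between points over $Y$ are arrows of $\cG$, and
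arrows between the remaining points are germs of congruences of $\cH$.  A
basis for the topology is given by the sets of germs of congruences of $\cH$
and of the maps $\Phi(g)$.  This is a basis because two congruences of $\cG$
with the same germ at a point agree on a clopen neighborhood of it.

We obtain an ample groupoid containing $\cH$ as the restriction to an open
invariant set, with complement equivalent to $\cG|Y$.  The assignment
$a\mapsto\Phi(a)$ extends $\Phi$ to a map $M(\cG)\to M(\cG\cup_\Phi\cH)$.
\end{construction}

\begin{proposition}\label{pushout}
The monoid $M(\cG\cup_\Phi\cH)$ is the pushout of
\[
M(\cG)\longleftarrow M(\cG|O)\longrightarrow M(\cH).
\]
\end{proposition}

\begin{proof}
We show that the map from the bar construction has contractible fiber over
each figure $b$.  The fiber is the realization of the simplicial groupoid
whose $p$-simplices are tuples $(a,i_1,\dots,i_p,j)$ with a congruence
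\[
\Phi(a)+\Phi(i_1)+\dots+\Phi(i_p)+j\cong b.
\]
Let $J_b$ be the category of pairs $(a,\theta)$, where
$\theta\colon\Phi(a)\to b$ is an embedding whose image contains $b_Y$.  A
morphism $(a,\theta)\to(a',\theta')$ is an embedding $g\colon a\to a'$ with
$\theta'\Phi(g)=\theta$.  Sending a tuple to the chain
$a\subset a+i_1\subset\cdots$ identifies the groupoid of $p$-simplices with
the groupoid of chains of $p$ morphisms in $J_b$.  The fiber is thus the
classifying space of $J_b$, and it suffices to see that $J_b$ is cofiltered.

It is nonempty, since $b_Y$ is covered by finitely many disjoint clopen sets
of the form $\Phi(a)$.  Given two objects $(a,\theta)$ and $(a',\theta')$,
the map $\theta'^{-1}\theta$ has the form $\Phi(g)$ near each point of
$a_Y$.  So we can cover $a_Y$ by finitely many disjoint clopen sets
$a_k\subset a$, with embeddings $g_k\colon a_k\to a'$ such that
$\theta'\Phi(g_k)=\theta$ on $\Phi(a_k)$.  The images of the $g_k$ overlap
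only in compact open subsets of $a'_O$.  Removing the preimages of the
overlaps leaves an object that maps to both of the given ones.  Finally, two
parallel morphisms out of $(a,\theta)$ have the same germs along $a_Y$, so
they agree on a clopen neighborhood of $a_Y$, whose inclusion equalizes
them.
\end{proof}

\begin{example}\label{special}
Taking $\cH$ empty gives a cofiber sequence
\[
K(\cG|O)\to K(\cG)\to K(\cG|Y).
\]
Next let $\varphi\colon\cG\to\cG'$ be an \'etale homomorphism, let $O'$ be
open and invariant in $\cG'$ with preimage $O$, and suppose $\varphi$ is anisomorphism over the complements of these sets.  Then $\cG'$ is equivalent
to the groupoid glued from $\cG$ and $\cG'|O'$, so $M(\cG')$ is the
corresponding pushout.  In particular, for open invariant sets $O_1$ and
$O_2$, the monoid of $O_1\cup O_2$ is the pushout of those of $O_1$ and
$O_2$ over that of $O_1\cap O_2$.
\end{example}

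We also need to keep track of effectiveness.

\begin{definition}
An open invariant set $O$ is \emph{essential} if it is dense and every idle
arrow lies over $O$.  An \emph{atom} is an orbit of isolated points with
trivial isotropy.  A groupoid is \emph{atomic} if it has an essential atom,
that is, if it is effective and has a dense atom.
\end{definition}

The restriction of $\cG$ to an atom has monoid $\one$, and we use the same
letter for the atom and for a one point figure in it.  A product of atomic
groupoids is atomic.  So is a groupoid whose restriction to an essential set
is atomic.

\begin{lemma}\label{essential}
If $O$ is essential in $\cG$ and $\Phi$ takes nonempty figures to nonempty
figures, then the open invariant set spanned by $\cH$ is essential in
$\cG\cup_\Phi\cH$.
\end{lemma}

\begin{proof}
A basic neighborhood $\Phi(a)$ of a point over $Y$ contains $\Phi(i)$ for
some nonempty $i\subset a_O$, which proves density.  By compactness,
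$\Phi(a)\to a$ is surjective.  So if $\Phi(g)$ fixes all points near a point
over $Y$, then so does $g$, and its germ there is an identity.
\end{proof}

Our second colimit makes an atom congruent to a given figure by repeatedly
replacing the one with the other.

\begin{construction}\label{subst}
Let $x$ be an atom of $\cG$ and $u$ a figure with at least two points.  For
a figure $a$, let $\hat a$ be the set of finite or infinite sequences
$(\xi_0,\xi_1,\dots)$ with $\xi_0\in a$ and $\xi_k\in u$ for $k>0$, in which
an entry has a successor exactly when it lies over $x$.  We topologize it as
the inverse limit of $a=a_0\leftarrow a_1\leftarrow\cdots$, where $a_{k+1}$
results from $a_k$ by replacing each point over $x$ with a copy of $u$, as
in Construction \ref{glue}.  Every clopen subset of $\hat a$ is a finite
disjoint union of sets $w\hat v$, where $w$ is a finite word of points over
$x$ and $v$ is clopen in $u$, or in $a$ if $w$ is empty.

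The groupoid $\cG[x=u]$ has unit space $\coprod_U\hat U$, with $U$ as
before.  An arrow between two finite sequences is an arrow of $\cG$ between
their last entries.  An arrow between infinite sequences $\xi$ and $\xi'$ is
an integer $l$ such that $\xi_{k+l}=\xi'_k$ for all large $k$.  A basic open
set of arrows consists of the germs of a map $w\hat v\to w'\hat v'$ that
replaces $w$ by $w'$ and applies a congruence $v\to v'$ to the next entry.
The assignment $a\mapsto\hat a$ is a map of monoids, and deleting the first
entry is a congruence $\hat x\cong\hat u$.
\end{construction}

\begin{proposition}\label{coeq}
The monoid $M(\cG[x=u])$ is the coequalizer of the maps
$x,u\colon\one\to M(\cG)$.  Hence $K(\cG[x=u])$ is the cofiber of
$[u]-[x]\colon\Sph\to K(\cG)$.  Every idle arrow of $\cG[x=u]$ lies at a
finite sequence and comes from an idle arrow of $\cG$.
\end{proposition}

\begin{proof}
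Put $\cE=\cG[x=u]$, and let $c\colon\cE\to\Z$ record the decrease in length
of a finite sequence, or the integer $l$.  View a unit $(\xi,n)$ of $\cE^c$
as the sequence $\xi$ with its entries placed at levels $n,n+1,\dots$.  The
arrows of $\cE^c$ are then the arrows that preserve levels.  Placing
$\hat a$ at level $n$ gives a map $M(\cG)\to M(\cE^c)$ for each $n$, and
these form a $\Z$-equivariant cocone on the doubly infinite diagram
\[
\cdots\xrightarrow{\,u\,}M(\cG)\xleftarrow{\,x\,}\one
\xrightarrow{\,u\,}M(\cG)\xleftarrow{\,x\,}\one\xrightarrow{\,u\,}\cdots.
\]

By Proposition \ref{pushout}, the segment from level $m$ to level $n$ has as
its colimit the monoid of an iterated gluing, whose points are the sequences
truncated at level $n$.  This monoid maps faithfully to $M(\cE^c)$, since
truncation is surjective and the points of $x$ have trivial isotropy.  By
compactness, each figure and each congruence of $\cE^c$ is a finite sum of
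basic ones, and so comes from some segment.  The cocone is therefore a
colimit.  Taking the colimit over $B\Z$ and using Lemma \ref{descent} gives
the coequalizer.

The first entry map $\hat v\to v$ is surjective, so an idle arrow at a
finite sequence comes from an idle arrow of $\cG$.  An arrow $l\ne0$ at an
infinite sequence acts as $w\eta\mapsto w'\eta$ for $\eta\in\hat u$, with
words $w$ and $w'$ that are as long as we like and have different lengths.
The equation $w\eta=w'\eta$ has at most one solution, and $\hat u$ has at
least two points, so the arrow is not idle.
\end{proof}

By Lemma \ref{closure}, products and substitutions of finitary groupoids are
finitary, and so is $\cG\cup_\Phi\cH$ when $\cG$, $\cG|O$ and $\cH$ are.
All three constructions preserve second countability, provided we choose
countable covers.

\begin{example}\label{basic}
Starting from finite sets of atoms, we obtain three effective finitary
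groupoids.
\begin{enumerate}
\item $\cV=\{x\}[x=2x]$.  Here $C=\hat x$ is the binary Cantor set, every
nonempty figure is congruent to $C$, and $\Aut(C)$ is Thompson's group $V$.
Thus $M(\cV)=*\sqcup BV$, and $K(\cV)\simeq0$.
\item $\cR=\{e,x\}[e=e+x]$.  The figure $e$ becomes $\N\cup\{\infty\}$, with
isotropy $\Z$ at $\infty$ acting by shifts.  We have $K(\cR)\simeq\Sph$,
generated by $[e]$, and $[x]=0$.
\item $\cW=\{a,z\}[a=2a+z]$.  This is atomic with atom $z$, and
$K(\cW)\simeq\Sph$ is generated by $[z]=-[a]$.
\end{enumerate}
Since $2(a+z)\cong a+z$ in $\cW$, Proposition \ref{coeq} provides a map
$j\colon M(\cV)\to M(\cW)$ with $j(C)=a+z$.  It takes nonempty figures to
nonempty figures.
\end{example}

\section{Full Groups}\label{groups}

We turn to the passage from monoids to groups.  A nonempty ample groupoid is
\emph{minimal and purely infinite} if every figure embeds in every nonempty
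figure.  The following proposition is known in substance: see \cite{Li} for
(2), and \cite{Mat} for (3) in the Hausdorff case.  We give proofs in the
generality that we need.

\begin{proposition}\label{full}
Let $\cG$ be minimal and purely infinite, and let $G=\Aut(u)$ for a nonempty
figure $u$.
\begin{enumerate}
\item Nonempty figures with the same class in $\pi_0K(\cG)$ are congruent.
\item If $\cG$ is second countable, then the natural map
$BG\to\Omega^\infty_0K(\cG)$ is acyclic.
\item If $\cG$ is effective, then every nontrivial normal subgroup of $G$
contains $[G,G]$.
\end{enumerate}
\end{proposition}

\begin{proof}
For nonempty $a$ and $b$, an embedding of $2b$ in $a$ shows that
$a\cong b+c$ with $c$ nonempty.  The congruence classes of nonempty figures
therefore form a group, which must be $\pi_0K(\cG)$.  This proves (1).

For (2), note that $u$ has no isolated points and that all orbits are dense.
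Fix $\xi\in u$, and let $E_p$ be the set of $(p+1)$-tuples of germs from
$\xi$ to pairwise distinct points of $u$.  The semisimplicial set
$E_\bullet$ is contractible, because any finite part of it is coned off by a
germ with a new target.  The germs in a tuple extend to disjoint embeddings
of a small neighborhood of $\xi$ whose images do not cover $u$.  By (1), $G$
therefore acts transitively on $E_p$.  The stabilizer of a tuple is
$\bigcup_k\Aut(v_k)$, for a strictly increasing sequence of clopen sets
$v_k$ exhausting the complement of the targets.  By Theorem \ref{gc}, the
composite
\[
(E_p)_{hG}\to BG\to\Omega^\infty_0K(\cG)
\]
is acyclic for every $p$.  Since $BG$ is the realization of
$(E_\bullet)_{hG}$, the fiber of the second map is a realization of acyclic
spaces, and so it is acyclic.

For (3), $G$ acts faithfully on $u$.  If $g\ne1$, choose a nonempty clopen
$w$ with $w\cap gw=\emptyset$ and $w\cup gw\ne u$.  Multiplying $g$ by the
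involution that exchanges $w$ and $gw$ by means of $g$ gives an element
fixing $w$ pointwise.  So $G$ is generated by the subgroups $\Aut(v)$ with
$v\ne u$ clopen.

Now suppose $g$ lies in a normal subgroup $N$.  For $h,h'\in\Aut(w)$ we have
$[h,h']=[[h,g],h']\in N$.  By (1), any clopen $v\ne u$ can be moved into $w$
by an element of $G$, so $\Aut(v)$ is abelian modulo $N$.  It remains to see
that $\Aut(v)$ and $\Aut(v')$ commute modulo $N$, which is clear unless
$v\cup v'=u$.  In that case choose a nonempty clopen
$d\subsetneq u\setminus v$, so $d\subset v'$.  A cyclic permutation of $v$
and two disjoint copies of $v$ inside $d$ is a commutator in
$\Aut(v\cup d)$.  It therefore lies in $N$, and it conjugates $\Aut(v)$ into
$\Aut(v')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
By Proposition \ref{full}(1), all nonempty figures are congruent, so
$M=M(\cG)$ is $*\sqcup BG$.  A congruence $\cG^0\cong2\cG^0$ gives a map
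$M(\cV)\to M$ that is bijective on components.  By the small object
argument, $M$ is obtained from $M(\cV)$ by attaching cells
$\Fr(S^{d-1})\to\Fr(D^d)$ with $d\ge1$.  It is thus a filtered colimit of
monoids $Q$ obtained from $M(\cV)$ by attaching finitely many such cells.

We claim that the underlying space of each $Q$ has finite skeleta.  This
holds for $M(\cV)=*\sqcup BV$ by \cite{Br2}.  Suppose it holds for $Q$, and
attach one more cell.  The result has the standard filtration by the number
$k$ of occurrences of the new cell (see \cite[\S6.2]{GKRW}), in which stage
$0$ is $Q$ and stage $k$ is obtained from stage $k-1$ by a pushout along
\[
Q\times(\partial D^{dk})_{h\Sigma_k}\to Q\times(D^{dk})_{h\Sigma_k}.
\]
This map adds finitely many cells in each dimension, all of dimension at
least $dk$.  Since $d\ge1$, only finitely many stages contribute to any
given dimension, and the claim follows.

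For $n\ge1$ we have $M\simeq\colim\tau_{\le n}Q$.  By almost compactness, the
identity of $M$ factors through some $\tau_{\le n}Q$, so $BG$ is a retract
of the $n$-th Postnikov section of a connected complex with finite skeleta.
It follows that $G$ is finitely presented, and that $H^i(G;-)$ preserves
filtered colimits for $i\le n$.  As $n$ is arbitrary, $G$ has type
$FP_\infty$, and hence type $F_\infty$ \cite[VIII.4 and VIII.7]{Br1}.
\end{proof}

\begin{example}\label{A}
The groupoid $\cV\times\Z$ is minimal, purely infinite and finitary, and its
$K$-theory vanishes by Proposition \ref{kunneth}.  Its full group is
\[
A=\Map(C,\Z)\rtimes V,
\]
where $\Map(C,\Z)$ is the group of locally constant functions.  We recover
the known facts that $A$ is acyclic \cite{PW} and of type $F_\infty$.  The
constant functions form a central subgroup $\Z$, and $A/\Z$ has type
$F_\infty$ as well, being the quotient of a group of type $F_\infty$ by a
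normal subgroup of type $F_\infty$ \cite[\S7.2]{Ge}.
\end{example}

\section{The Cone on a Point}\label{cone}

Our goal in this section is the following theorem.

\begin{theorem}\label{T}
There is a second countable, finitary, atomic groupoid $\cT$ with
$K(\cT)\simeq0$.
\end{theorem}

The complement of the atom in $\cT$ must have $K$-theory $\Sigma\Sph$, whose
Euler characteristic is negative.  We obtain this from the free group $F_2$,
which we make act faithfully with the help of the acyclic group $A$.

Define a groupoid $\cP$ whose unit space is the one point compactification
$p=(\N\times C)\cup\{\infty\}$.  Over $\N\times C$ it is the product of
$\cV$ with the pair groupoid of $\N$, so this part is equivalent to $\cV$.
The isotropy group at $\infty$ is $A$.  An element $(f,g)\in A$ acts by
$(n,\xi)\mapsto(n+f(\xi),g\xi)$ for large $n$, and a basic neighborhood of
it consists of the element itself and the germs of this map at the points
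with $n\ge k$.  Every nontrivial element of $A$ moves points arbitrarily
close to $\infty$, so $\N\times C$ is essential.

\begin{lemma}\label{P}
The groupoid $\cP$ is finitary, and $[p]\colon\Sph\to K(\cP)$ is an
equivalence.
\end{lemma}

\begin{proof}
Since $K(\cV)\simeq0$, Example \ref{special} gives
$K(\cP)\simeq\Sigma^\infty_+BA\simeq\Sph$, generated by $[p]$.

Put $\Lambda=A/\Z$.  Let $\cP'$ be the open subgroupoid of
$\cP\times\Lambda$ consisting of all arrows over $\N\times C$ and the pairs
$(\alpha,\alpha\Z)$ at $\infty$.  The projection $c\colon\cP'\to\Lambda$ is
surjective on every isotropy group, so the skew product is equivalent to the
kernel of $c$.  This kernel is $\cP$ with its isotropy at $\infty$ reduced
to the shifts, which is the groupoid glued from $\cR$ and $\cV$ along
$x\mapsto C$.  It is therefore finitary.  Since $\Lambda$ has type
$F_\infty$, Lemmas \ref{descent} and \ref{closure} show that $\cP'$ is
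finitary.  Finally, $\cP'\to\cP$ is \'etale and is an isomorphism at
$\infty$.  By Example \ref{special}, $M(\cP)$ is the pushout of the almost
compact monoids $M(\cP')\leftarrow M(\cV\times\Lambda)\to M(\cV)$.
\end{proof}

\begin{lemma}\label{F}
There is a finitary atomic groupoid $\cF$, with atom $z$, and a figure $p$
of $\cF$ with an action of $F_2$, which together induce an equivalence
$\Sigma^\infty_+BF_2\vee\Sph\to K(\cF)$.
\end{lemma}

\begin{proof}
The group $V$ contains $F_2$, and a choice of inclusion gives a map
$\rho\colon M(F_2)\to M(\cV)$.  Let $\cF$ be glued from $\cP\times F_2$ and
$\cW\times\cW$ along
\[
j\otimes j\rho\colon M(\cV\times F_2)\simeq M(\cV)\otimes M(F_2)
\longrightarrow M(\cW)\otimes M(\cW)\simeq M(\cW\times\cW).
\]
It is finitary.  Since $K(\cV\times F_2)\simeq0$, its $K$-theory is the
wedge of $K(\cP\times F_2)\simeq\Sigma^\infty_+BF_2$ and
$K(\cW\times\cW)\simeq\Sph$, as claimed.

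The groupoid $\cW\times\cW$ is atomic and spans a dense subset of $\cF$, so
we need only check that no arrow $(\alpha,\lambda)\in A\times F_2$ at
$\infty$ is idle.  If $\alpha\ne1$, it moves off themselves some nonempty
compact open sets $w\subset\N\times C$ arbitrarily close to $\infty$, and
then $(\alpha,\lambda)$ moves $j(w)\times j(C)$ off itself.  If $\alpha=1$
and $\lambda\ne1$, then $\lambda$ moves some nonempty clopen $w\subset C$
off itself, and the arrow does the same to $j(\{n\}\times C)\times j(w)$ for
all large $n$.
\end{proof}

The other ingredient is a cone on the circle $B\Z$.

\begin{lemma}\label{C}
There is a finitary groupoid $\cC$ with $K(\cC)\simeq0$ that has an
essential orbit of isolated points with isotropy $\Z$.
\end{lemma}

\begin{proof}
Let $\Phi\colon M(\cR)\to M(\Z)\to\one$ take a figure to its finite set of
points over $\infty$.  It sends $e$ to a point, so it is an equivalence on
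$K$-theory.  The open invariant subset $\cR\times x$ of $\cR\times\cR$ is
equivalent to $\cR$.  Let $\cD$ be glued from $\cR\times\cR$ and the one
point groupoid along $\Phi$.  Then $K(\cD)\simeq K(\cR\times\cR)\simeq\Sph$,
generated by the image $q$ of $e\times e$.

The figure $q$ consists of a point $(\infty,\infty)$ with isotropy $\Z^2$
and two sequences of isolated points converging to it.  The points
$(\infty,m)$ belong to an atom $x'$, whose class is $[e\times x]=0$.  The
points $(n,\infty)$ belong to an orbit $y$ with isotropy $\Z$.  The two
factors of $\Z^2$ shift the two sequences, so every idle arrow of $\cD$ lies
over $y$.

Put $\cC=\cD[x'=q]$.  By Proposition \ref{coeq}, $K(\cC)\simeq0$, and the
idle arrows lie at the finite sequences ending over $y$.  These sequences
form an orbit of isolated points with isotropy $\Z$, and the orbit is dense
because $q$ contains points of $y$.
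\end{proof}

\begin{proof}[Proof of Theorem \ref{T}]
The essential orbit of $\cC$ has monoid $\Fr(B\Z)$, and a map out of this is
a figure with an automorphism.  Let $t_1$ and $t_2$ generate $F_2$.  We glue
two copies of $\cC$ to $\cF$, the first along the automorphism $t_1$ of $p$,
and the second along the automorphism $t_2+\mathrm{id}$ of $p+z$.  The
result $\cT$ is finitary, and it is atomic by Lemma \ref{essential}.  Since
$K(\cC)\simeq0$, the spectrum $K(\cT)$ is the cofiber of
\[
\Sigma^\infty_+B\Z\vee\Sigma^\infty_+B\Z\longrightarrow
\Sigma^\infty_+BF_2\vee\Sph.
\]
On homology, this map takes the standard bases to $[p],[p]+[z]$ in degree
$0$ and to $t_1,t_2$ in degree $1$.  It is therefore an equivalence.  All
the groupoids we have used are second countable.
\end{proof}

\section{Proof of Realization}\label{realization}

This section completes the proofs of Theorems \ref{all} and \ref{simple} by
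attaching cells.  We call $\cG'$ an \emph{enlargement} of $\cG$ if $\cG$ is
the restriction of $\cG'$ to an open invariant set, and $\cG'$ is finitary,
or second countable, whenever $\cG$ is.  The tensor powers of $\cT$ first
let us cone off a family of figures.

\begin{proposition}\label{family}
Let $\cG$ be atomic, let $Z$ be a finite simplicial complex, and let
$L\colon Z\to M(\cG)$ be a map whose values are nonempty figures.  Then
$\cG$ has an atomic enlargement $\cG'$ such that $K(\cG)\to K(\cG')$ is the
cofiber of the induced map $\Sigma^\infty_+Z\to K(\cG)$.
\end{proposition}

\begin{proof}
For a finite set $\sigma$, let $T^\sigma=M(\cT^\sigma)$ be the tensor
product of copies of $M(\cT)$ indexed by $\sigma$.  Inserting the atom makes
this a functor of inclusions, with $T^\emptyset=\one$.  Let $Z'$ be a
subcomplex of $Z$.  The colimit of the constant diagram $\one$ over the poset of
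nonempty simplices of $Z'$ is $\Fr(Z')$, so we can form the pushout
\[
N(Z')=M(\cG)\amalg_{\Fr(Z')}\colim_{\sigma\in Z'}T^\sigma.
\]
Since $K(T^\sigma)\simeq0$ for nonempty $\sigma$, the spectrum $K(N(Z))$ is
the required cofiber.

We show by induction that $N(Z')$ is the monoid of an atomic enlargement of
$\cG$, starting with $N(\emptyset)=M(\cG)$.  Adding a simplex $\sigma$ whose
boundary lies in $Z'$ gives
\[
N(Z'\cup\sigma)=N(Z')\amalg_{R}T^\sigma,\qquad
R=\colim_{\tau\subsetneq\sigma}T^\tau,
\]
where $\tau$ is now allowed to be empty.  Let $O$ be the set of units of
$\cT^\sigma$ with at least one coordinate in the atom.  Repeated use of the
last statement of Example \ref{special} identifies $R\to T^\sigma$ with
$M(\cT^\sigma|O)\to M(\cT^\sigma)$.  By Proposition \ref{pushout},
$N(Z'\cup\sigma)$ is the monoid of a glued groupoid.  This is an
enlargement, since $R$ and $T^\sigma$ are almost compact.

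The set $O$ is essential because it contains the atom of $\cT^\sigma$.
Every nonempty figure over $O$ has that atom as a summand, and the map
$R\to N(Z')$ takes the atom to a value of $L$.  Lemma \ref{essential} now
shows that the glued groupoid is atomic.
\end{proof}

A sphere of dimension at least $2$ carries no interesting families of
figures, since $M(\cG)$ is $1$-truncated.  Homology spheres do, by the
following form of an idea of Hausmann and Vogel \cite{HV}.

\begin{lemma}\label{spheres}
Let $\alpha\in\pi_nK(\cG)$ with $n\ge0$.  There are a finite based complex
$Z$, a map $L\colon Z\to M(\cG)$, and an equivalence
$\Sigma^\infty Z\simeq\Sigma^n\Sph$ under which the adjoint of
$L-L(*)\colon Z\to\Omega^\infty K(\cG)$ is $\alpha$.
\end{lemma}

\begin{proof}
For $n=0$, write $\alpha$ as a difference of figures and take $Z=S^0$.
Suppose $n\ge1$.  Since $K$ preserves filtered colimits, we may restrict to
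the orbits meeting a compact open set, and so assume that there is a full
figure $w$.  Put $G=\colim_k\Aut(kw)$.  By Theorem \ref{gc}, the map
$BG\to\Omega^\infty_0K(\cG)$ is acyclic.  A map from a finite complex to
$BG$ factors through some $B\Aut(kw)\subset M(\cG)$, so it suffices to map
$Z$ to $BG$.  For $n=1$ we can take $Z=S^1$.  For $n\ge2$, put $G'=[G,G]$.
Then $BG'^+$ is the universal cover of $\Omega^\infty_0K(\cG)$, and we
regard $\alpha$ as an element of $\pi_n(BG'^+)$.

Each finite subset of $G'$ lies in a finitely generated perfect subgroup.
Indeed, it lies in $[H,H]$ for a finitely generated $H\subset\Aut(kw)$.
Inside $H\wr A_5\subset\Aut(5kw)$, write $h_i$ for the copy of $h$ in the
$i$-th factor.  Let $P$ be generated by $A_5$ and its conjugates by the
$h_1$, where $h$ runs through finitely many generators of $H$.  Then $P$ is
perfect and finitely generated, and it contains each $h_1h_i^{-1}$.  It
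therefore contains $[h_1h_2^{-1},h'_1h_3'^{-1}]=[h,h']_1$ for generators $h$
and $h'$, along with the conjugates of these elements by $H_1$.  So it
contains $[H,H]_1$.

It follows that every finite subcomplex of $BG'$ lies in a finite subcomplex
$Z_1$ with perfect fundamental group: we add generators for such a $P$, and
finitely many relations expressing all edges as words in these generators
and the generators as products of commutators.  Thus $BG'^+$ is the filtered
colimit of the $Z_1^+$, and $\alpha$ lifts to a map $S^n\to Z_1^+$ for one
of them.  Let $Z_2$ be the homotopy pullback of $Z_1\to Z_1^+$ along this
map, so that $Z_2\to S^n$ is acyclic.  Since $Z_1^+$ is simply connected and
finite, $\Omega Z_1^+$ has finite skeleta.  Hence so does the fiber of
$S^n\to Z_1^+$, and so does $Z_2$, which is fibered over $Z_1$ with that
fiber.

Let $Z_3$ be the $(n+1)$-skeleton of $Z_2$.  The group $H_{n+1}(Z_3)$ is
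finitely generated and free.  As $H_{n+1}(Z_2)=0$, it is spanned by the
attaching maps of the $(n+2)$-cells of $Z_2$.  We can therefore represent a
basis by maps of spheres that become null in $Z_2$.  Attaching cells along
these maps gives a finite complex $Z$ with a homology equivalence
$Z\to Z_2$, as required.
\end{proof}

\begin{corollary}\label{cell}
Let $\cG$ be an atomic groupoid containing $\cW$ as the restriction to an
open invariant set, and let $\alpha\in\pi_nK(\cG)$ with $n\ge-1$.  Then
$\cG$ has an atomic enlargement $\cG'$ such that $K(\cG)\to K(\cG')$ is the
cofiber of $\alpha$.
\end{corollary}

\begin{proof}
Glue $\cP$ to $\cG$ along $j\colon M(\cV)\to M(\cW)\to M(\cG)$.  By Lemmas
\ref{essential} and \ref{P}, this is an atomic enlargement with $K$-theory
$K(\cG)\vee\Sph$, the new summand being generated by $[p]$.  This settles
the case $n=-1$, where $\alpha=0$.  For $n\ge0$, take $Z$ and $L$ from Lemma
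\ref{spheres}, and apply Proposition \ref{family} to the family $L+p$.  We
obtain the cofiber of the map
\[
\Sigma^n\Sph\vee\Sph\longrightarrow K(\cG)\vee\Sph
\]
given by $(\alpha,0)$ on the first summand and $([L(*)],1)$ on the second.
This is the cofiber of $\alpha$.
\end{proof}

One more substitution makes an atomic groupoid minimal, at the cost of one
copy of $\Sph$.

\begin{lemma}\label{minimal}
Let $\cG$ be an atomic groupoid containing $\cW$ as above and having a full
figure.  Suppose $K(\cG)\simeq\Sph\vee X$, with first summand $K(\cW)$.
Then for a suitable figure $u$, the groupoid $\cG[z=u]$ is effective,
minimal and purely infinite, and its $K$-theory is $X$.
\end{lemma}

\begin{proof}
Start with a full figure containing two points of the atom $z$.  Since
$[z]=-[a]$ generates $\pi_0K(\cW)$, we can add copies of $z$ or $a$ to get a
full figure $u$ whose class has first coordinate $0$.  The first coordinate
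of $[u]-[z]$ is then a unit, so its cofiber is $X$.  By Proposition
\ref{coeq}, this is the $K$-theory of $\cG[z=u]$, and $\cG[z=u]$ is
effective.

Each figure of $\cG[z=u]$ is a sum of figures $\hat v$.  So it embeds in a
multiple of $\hat u$, and if it is nonempty, it contains a copy of
$\hat z\cong\hat u$ because the atom is dense.  Finally, $\hat u$ contains
$2\hat z\cong2\hat u$, and hence every multiple of $\hat u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{all}]
Choose a CW structure on $X$ with cells of nonnegative dimension, and well
order the cells so that the initial segments $X_\beta$ are subcomplexes.
Start with $\cG_0=\cW$, apply Corollary \ref{cell} at successor stages, and
take unions at limit stages.  We obtain atomic groupoids $\cG_\beta$ with
compatible equivalences $K(\cG_\beta)\simeq\Sph\vee X_\beta$, and finally an
atomic $\cG$ with $K(\cG)\simeq\Sph\vee X$.  One more application of
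Corollary \ref{cell} kills the summand $\Sph$ and gives an effective
groupoid with $K$-theory $X$.

For any ample groupoid, a small skeleton of the category of figures and
embeddings is an assembler in the sense of \cite{Za}, where a family covers
if the images of its members do.  Indeed, the empty figure is initial, all
morphisms are monic, and intersections give common refinements.  The
$K$-theory of this assembler is that of the symmetric monoidal category
whose objects are finite tuples of nonempty figures and whose morphisms are
finite disjoint covers.  Summing a tuple is a symmetric monoidal functor
from this category to the groupoid of figures.  Its comma category over $b$
has a terminal object, namely $(b)$, or the empty tuple if $b$ is empty.  So
the two $K$-theories agree; compare \cite{KLMMS}.

Now suppose the homotopy groups of $X$ are countable.  We can use countably
many cells, so the groupoid $\cG$ with $K(\cG)\simeq\Sph\vee X$ is second
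countable.  To give it a full figure, list the nonempty compact open subsets
of $\cG^0$ as $b_0,b_1,\dots$.  Glue the space $\N\cup\{\infty\}$, with only
identity arrows, to $\cG$ along $n\mapsto b_n$.  The result is atomic, and
the image $u_0$ of $\N\cup\{\infty\}$ is a full figure.  By Example
\ref{special}, the $K$-theory has gained a summand $\Sph$ generated by
$[u_0]$.  We remove this summand by gluing on $\cT$ along the map that sends
its atom to $u_0$.  The result is still atomic, and the image of a full
figure of $\cT$ is full in it.  Lemma \ref{minimal} now applies.
Restricting the groupoid it provides to a nonempty compact open set changes
it only by an equivalence.  Such a set is metrizable and has no isolated
points, so it is a Cantor set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{simple}]
Since $X$ is finite, the groupoid $\cG$ with $K(\cG)\simeq\Sph\vee X$ in the
preceding proof is reached from $\cW$ by finitely many enlargements.  It is
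therefore finitary and second countable, and it has a full figure by Lemma
\ref{closure}.  Lemma \ref{minimal} gives a groupoid $\cG[z=u]$ with
$K$-theory $X$, which is again finitary and second countable.  Restrict it
to a nonempty compact open set, and let $G$ be the full group.  Since
$\pi_0X=0$, Theorem \ref{finite} shows that $G$ has type $F_\infty$.
Proposition \ref{full}(2) gives an acyclic map $BG\to\Omega^\infty X$.  If
$\pi_1X=0$, then $G$ is perfect, so this map is the plus construction, and
$G$ is simple by Proposition \ref{full}(3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{homology}]
The groups of Theorem \ref{simple} are infinite, since they contain every
finite symmetric group.  For (1), $Y$ is the infinite loop space of a simply
connected spectrum with finite skeleta, and we take $X$ to be its
$n$-skeleton.  For (2), let $Z$ be a wedge of Moore spaces with the given
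homology, and take $X=\Sigma^\infty Z$.  Since $Z$ is $(k-1)$-connected, the
map $Z\to\Omega^\infty\Sigma^\infty Z$ is an isomorphism on homology in
degrees less than $2k$.  For (3), take $X$ to be a wedge of spheres, one for
each generator.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDH} G.~Baumslag, E.~Dyer, and A.~Heller, \emph{The topology of
discrete groups}, J. Pure Appl. Algebra \textbf{16} (1980).

\bibitem{BHM} J.~Belk, J.~Hyde, and F.~Matucci, \emph{Finite germ
extensions}, preprint, 2024.

\bibitem{Br1} K.~S. Brown, \emph{Cohomology of Groups}, Graduate Texts in
Math. 87, Springer, 1982.

\bibitem{Br2} K.~S. Brown, \emph{Finiteness properties of groups}, J. Pure
Appl. Algebra \textbf{44} (1987).

\bibitem{CC} M.~Calle and D.~Chan, \emph{Segal $K$-theory factors through
Waldhausen categories}, preprint, 2025.

\bibitem{EM} A.~D. Elmendorf and M.~A. Mandell, \emph{Permutative
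categories, multicategories, and algebraic $K$-theory}, Algebr. Geom. Topol.
\textbf{9} (2009).

\bibitem{Fa} D.~S. Farley, \emph{Finiteness and CAT(0) properties of diagram
groups}, Topology \textbf{42} (2003).

\bibitem{FK} D.~Fuentes-Keuthan, \emph{Modeling connective spectra via
multicategories}, arXiv:1909.11148.

\bibitem{GKRW} S.~Galatius, A.~Kupers, and O.~Randal-Williams,
\emph{Cellular $E_k$-algebras}, arXiv:1805.07184.

\bibitem{Ge} R.~Geoghegan, \emph{Topological Methods in Group Theory},
Graduate Texts in Math. 243, Springer, 2008.

\bibitem{GGN} D.~Gepner, M.~Groth, and T.~Nikolaus, \emph{Universality of
multiplicative infinite loop space machines}, Algebr. Geom. Topol.
\textbf{15} (2015).

\bibitem{HV} J.-C. Hausmann and P.~Vogel, \emph{The plus construction and
lifting maps from high dimensional manifolds}, Proc. Sympos. Pure Math.
\textbf{32} (1978).

\bibitem{KT} D.~M. Kan and W.~P. Thurston, \emph{Every connected space has
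the homology of a $K(\pi,1)$}, Topology \textbf{15} (1976).

\bibitem{KLMMS} A.~Kupers, E.~Lemann, C.~Malkiewich, J.~Miller, and R.~J.
Sroka, \emph{Scissors automorphism groups and their homology}, preprint,
2024.

\bibitem{Li} X.~Li, \emph{Ample groupoids, topological full groups,
algebraic $K$-theory spectra and infinite loop spaces}, Forum Math. Pi
\textbf{13} (2025).

\bibitem{Man} M.~A. Mandell, \emph{An inverse $K$-theory functor}, Doc.
Math. \textbf{15} (2010).

\bibitem{Mat} H.~Matui, \emph{Topological full groups of one-sided shifts of
finite type}, J. Reine Angew. Math. \textbf{705} (2015).

\bibitem{MS} D.~McDuff and G.~Segal, \emph{Homology fibrations and the
``group-completion'' theorem}, Invent. Math. \textbf{31} (1976).

\bibitem{MiSt} A.~Miller and B.~Steinberg, \emph{Homology and $K$-theory for
self-similar actions of groups and groupoids}, preprint, 2024.

\bibitem{PW} M.~Palmer and X.~Wu, \emph{Embedding groups into simple acyclic
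groups}, preprint, 2025.

\bibitem{Pi} M.~V. Pimsner, \emph{A class of $C^*$-algebras generalizing
both Cuntz--Krieger algebras and crossed products by $\Z$}, Fields Inst.
Commun. \textbf{12} (1997).

\bibitem{RSW} M.~Ramzi, V.~Sosnilo, and C.~Winges, \emph{Every spectrum is
the $K$-theory of a stable category}, preprint, 2024.

\bibitem{RW} O.~Randal-Williams, \emph{`Group-completion', local coefficient
systems and perfection}, Q. J. Math. \textbf{64} (2013).

\bibitem{SW} M.~Szymik and N.~Wahl, \emph{The homology of the
Higman--Thompson groups}, Invent. Math. \textbf{216} (2019).

\bibitem{Th} R.~W. Thomason, \emph{Symmetric monoidal categories model all
connective spectra}, Theory Appl. Categ. \textbf{1} (1995).

\bibitem{Thu} W.~Thumann, \emph{Operad groups and their finiteness
properties}, Adv. Math. \textbf{307} (2017).

\bibitem{Za} I.~Zakharevich, \emph{The $K$-theory of assemblers}, Adv. Math.
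\textbf{304} (2017).

\end{thebibliography}

\end{document}
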